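\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\tT}{\widetilde{\mathsf{T}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

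\title[Random data NLS in the full subcritical range]{Random data Cauchy problem for nonlinear Schr\"odinger equations on $\R^d$ in the full probabilistically subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35R60}

\begin{document}

\begin{abstract}
We study the Schr\"odinger equations on $\R^d$ with nonlinearities $\pm\partial(\overline u^{\,a+1})$ and $\pm|u|^{2a}u$ and Wiener randomized data, for all dimensions and all mass-supercritical integers $a$. We prove almost sure local well-posedness and small data scattering in the modulation space $M^{2,q_*}_s$, where $\frac1{q_*}=\frac12-\frac1{2ad}$ and $s>0$ is arbitrary. This includes data of infinite mass and of any Sobolev regularity above $-\frac1{2a}$, and no renormalization is needed. Up to the endpoint, the range is optimal for the Picard series. For defocusing energy-subcritical powers and spatially localized data, we prove almost sure global existence and scattering in the same range without smallness. For the cubic equation on $\R^3$ this reaches every regularity above $-\frac12$.
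\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{NLS}
(i\partial_t+\Delta)u=\pm\cN(u),\qquad u(0,\cdot)=\phi,
\end{equation}
for $u:\R\times\R^d\to\C$, with one of the two nonlinearities
\[
\text{(A)}\quad \cN(u)=\partial(\overline u^{\,m}),\ \ m=a+1,
\qquad\qquad
\text{(B)}\quad \cN(u)=|u|^{2a}u .
\]
In both cases $a$ is a positive integer. The operator $\partial$ is $|\nabla|$ or a nonzero linear combination of the $\partial_{x_j}$. We write $p$ for the degree of $\cN$, so $p=m$ in case (A) and $p=2a+1$ in case (B). The two equations have the same scaling critical regularity $s_c=\frac d2-\frac1a$. We always assume $s_c>0$, that is,
\[
ad\ge3 .
\]
In case (A) this means $d+m\ge5$.

Let us recall what is known. The deterministic theory of (A) is due to Gr\"unrock \cite{Gru} and Hirayama \cite{H}. The use of random data below the deterministic threshold goes back to Bourgain \cite{Bou96} and Burq and Tzvetkov \cite{BT1}. B\'enyi, Oh, and Pocovnicu \cite{BOP1,BOP2} developed it for the cubic equation on $\R^d$ with the Wiener randomization. For (A), Hirayama and Okamoto \cite{HO} obtained almost sure local well-posedness and small data scattering in $H^s$ when $s>\max(\frac{d-1}ds_c,\frac{s_c}2,s_c-\frac d{2(d+1)})$. The range for the cubic equation was enlarged in \cite{BOP3,DLM,SSW1}, and by Casteras, F\"oldes, and Uraltsev \cite{CFU}, who reach $s>\max(\frac{d-3}4,\frac{d-4}2)$ for $d\ge3$. All these results require finite mass. Negative regularities have been reached with other randomizations, such as those of \cite{BTT,SSW2}.

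On the torus, Deng, Nahmod, and Yue \cite{DNY} solved the Wick ordered equation (B), for Gaussian data with power law coefficients, at every regularity above the probabilistic scaling exponent $-\frac1{p-1}=-\frac1{2a}$. Oh, Okamoto, Pocovnicu, and Tzvetkov \cite{OOPT} observed that no result was available for the Wiener randomization of a general function of negative regularity on $\R^d$. They asked whether additional Fourier--Lebesgue regularity is needed. We show that the exponent $-\frac1{2a}$ can be reached on $\R^d$ for both (A) and (B), and we determine how much Fourier summability the Picard series requires.

Fix $\psi\in C_c^\infty(\R^d)$, supported in $[-1,1]^d$, with $\sum_{n\in\Z^d}\psi(\xi-n)=1$, and put $\phi_n=\psi(D-n)\phi$. Let $g_n$ be independent standard complex Gaussians on $(\Omega,P)$. The Wiener randomization and its dyadic truncations are
\[
\phi^\omega=\sum_{n\in\Z^d}g_n(\omega)\phi_n,\qquad
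\phi^\omega_{<N}=\sum_{|n|<N}g_n(\omega)\phi_n .
\]
Let $u_N$ be the smooth solution of \eqref{NLS} with datum $\phi^\omega_{<N}$. We abbreviate the modulation space $M^{2,q}_s$ to $M^q_s$, write $M^q=M^q_0$, and define the exponent $q_*$:
\[
\norm{\phi}_{M^q_s}=\big\|\lr n^s\norm{\phi_n}_{L^2}\big\|_{\ell^q_n},
\qquad
\frac1{q_*}=\frac12-\frac1{2ad}.
\]
Note that $M^2_s=H^s$ and $2<q_*<4$.

\begin{thm}\label{thm:LWP}
Let $s>0$ and $\phi\in M^{q_*}_s$. There are $C,\gamma>0$ such that, for every $0<T<1$, the following holds with probability at least $1-C\exp(-T^{-\gamma})$. All the $u_N$ exist on $[-T,T]$ and converge in $C([-T,T];M^{q_*})\cap L^{2a}_{\rm loc}$ to a solution $u$ of \eqref{NLS} with datum $\phi^\omega$. The Picard series of $u$ converges absolutely in $C([-T,T];M^{q_*})$. In particular, a local solution exists almost surely.
\end{thm}

As in \cite{DNY}, the solution is singled out as the limit of the smooth solutions, and $\cN(u)$ is the distributional limit of $\cN(u_N)$. In case (A) we have $\overline u^{\,m}\in L^1_{\rm loc}$, so $\cN(u)$ also has its usual meaning.

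\begin{thm}\label{thm:GWP}
Let $s>0$ and $\phi\in M^{q_*}_s$. There are $C,\gamma>0$ such that, for every $0<\eps<1$, the following holds with probability at least $1-C\exp(-\eps^{-\gamma})$. The solutions with data $\eps\phi^\omega_{<N}$ are global and converge in $L^\infty(\R;M^{q_*})$ to a solution $u$. Moreover $u$ scatters, in the sense that $e^{-it\Delta}u(t)$ has limits in $M^{q_*}$ as $t\to\pm\infty$.
\end{thm}

By H\"older's inequality, both theorems apply to $\phi\in M^q_s$, $2\le q\le\infty$, whenever
\begin{equation}\label{range}
s>\max\Big(0,\frac d{q_*}-\frac dq\Big).
\end{equation}
They therefore apply if $\lr\xi^s\widehat\phi\in L^q$ with such $q,s$. A basic example is
\begin{equation}\label{Bessel}
\widehat\phi(\xi)=\lr\xi^{-\frac d2-s_0},\qquad s_0>-\frac1{2a},
\end{equation}
for which $\phi^\omega\notin H^{s_0}$ almost surely. The special case $q=2$ contains the setting of \cite{HO}, with Gaussian coefficients, and there the regularity persists.

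\begin{cor}\label{cor:Hs}
If $\phi\in H^s$ with $s>0$, then the convergence of $u_N$ and the scattering in Theorems \ref{thm:LWP} and \ref{thm:GWP} hold in $H^s$.
\end{cor}

We next turn to large data.

\begin{thm}\label{thm:large}
Consider {\rm(B)} with the defocusing sign $+$ and $0<s_c<1$. Let $s>0$, and suppose that $x^\beta\phi\in M^{q_*}_s$ for every multi-index $\beta$. Then, almost surely, $u_N$ converges in $L^\infty(\R;M^{q_*})$ to a global solution that scatters in $M^{q_*}$.
\end{thm}

Every multiple of \eqref{Bessel} satisfies this hypothesis. For the cubic equation on $\R^3$ we thus obtain large global solutions at each regularity above $-\frac12$, which is the regularity of the Gaussian free field.

Up to the endpoint, \eqref{range} is optimal for the Picard series.

\begin{prop}\label{prop:sharp}
Assume $\psi\ge0$. Let $2\le q\le\infty$, $s<\max(0,\frac d{q_*}-\frac dq)$, and $T>0$. There are $c>0$, times $0<t_N\le T$, and band-limited functions $\phi^{[N]}\to0$ in $M^q_s$ with the following property. For large $N$, the term $U_N$ of degree $2a+1$ in the Picard series of the randomization of $\phi^{[N]}$ satisfies
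\[
P\big(\norm{U_N(t_N)}_{M^q_s}\ge N^c\big)\ge c .
\]
\end{prop}

\begin{rmk}
Proposition \ref{prop:sharp} does not exclude solutions constructed by other means. We do not treat the endpoint of \eqref{range} or non-Gaussian coefficients. We also do not obtain large global solutions of (A).
\end{rmk}

The proof has two main parts. First, we estimate a term of the expansion in which the frequencies below $L$ are frozen, and only $r$ random inputs lie above $L$. Since mixed moments of complex Gaussians are nonnegative, such a term is dominated by a stationary random field on a torus. We bound that field by the Gaussian Poincar\'e inequality, without enumerating pairings. The estimate loses a factor $L^{Cr}$. Second, we choose $L$ separately for each term, in such a way that this loss is smaller than the gain from the random inputs. This controls enough terms for the rest of the series to be summed deterministically.

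Several ingredients are borrowed. Higher order expansions appear in \cite{BOP3,CFU}. Conditioning on low frequencies is an idea of Bringmann \cite{Bri} and of \cite{DNY}. The function space comes from \cite{HHK,HTT}, and the recovery of the derivative in (A) from \cite{Gru,H}. Our use of positivity is a form of the Hardy--Littlewood majorant principle, and our shrinking of radii of convergence is familiar from small divisor theory. Theorem \ref{thm:large} uses the pseudo-conformal transform, much as the lens transform is used in \cite{BTT}, followed by an energy estimate of the type found in \cite{BT2,DSS}.

The paper is organized as follows. Section \ref{S:prob} contains the Gaussian tools, and Section \ref{S:spaces} the function spaces and deterministic estimates. Section \ref{S:nonlinear} carries out the first part of the argument. Section \ref{S:proof} carries out the second and proves the theorems. Proposition \ref{prop:sharp} is proved in Section \ref{S:sharp}.

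\subsection*{Notation}
We put $S(t)=e^{it\Delta}$. The \emph{spectrum} of a function is the support of its spatial Fourier transform. In Sections \ref{S:prob}--\ref{S:proof} we fix $2\le q<q_*$ and $0<\delta\le1$ with $M^{q_*}_s\subset M^q_{6\delta}$. We then fix
\[
\sigma=d\Big(\frac12-\frac1q\Big)<\frac1{2a},\qquad
\max\Big(\frac14,a\sigma\Big)<\nu<\frac12,\qquad
\kappa=\frac{(p-1)\nu}a .
\]
Thus $\max(\frac14,(p-1)\sigma)<\kappa<1$. For every cube $Q$ of side $\ell(Q)\ge1$,
\begin{equation}\label{Holder}
\sum_{\xi\in Q\cap\Z^d}|\lambda(\xi)|\lesssim\ell(Q)^{2\sigma}\norm\lambda_{\ell^{q/2}} .
\end{equation}
Let $B_1=\{n:|n|<2\}$ and $B_j=\{n:2^{j-1}\le|n|<2^j\}$ for $j\ge2$. We set
\begin{equation}\label{blocks}
z_j=S(t)\sum_{n\in B_j}g_n\phi_n,\qquad c_n=\norm{\phi_n}_{L^2},\qquad
\alpha_j=\norm{c_n}_{\ell^q(B_j)}\lesssim2^{-6\delta j}.
\end{equation}
Constants may depend on an upper bound for $\norm\phi_{M^{q_*}_s}$.

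\section{The probabilistic lemmas}\label{S:prob}

We use hypercontractivity in its vector-valued form (see \cite[\S3.2]{dG}) and the Gaussian Poincar\'e inequality.

\begin{lem}\label{lem:hyper}
Let $F$ be a polynomial of degree at most $r$ in finitely many of the $g_n,\overline{g_n}$, with values in a normed space. For $k,\lambda\ge1$,
\[
(\E\norm F^k)^{1/k}\le C_rk^{r/2}\,\E\norm F,\qquad
P(\norm F>\lambda\,\E\norm F)\le C_r\exp(-\lambda^{2/r}/C_r).
\]
If $F$ is scalar, then $\E|F-\E F|^2\le\sum_n\E\big(|\partial_{g_n}F|^2+|\partial_{\overline{g_n}}F|^2\big)$.
\end{lem}

Write $g^+=g$ and $g^-=\overline g$. For fixed signs $\iota_1,\dots,\iota_r$ and $\nn=(n_1,\dots,n_r)$, put $g_\nn=\prod g_{n_i}^{\iota_i}$ and $\xi(\nn)=\sum\iota_in_i$. Since $\E\, g^k\overline g^{\,l}=k!\,\mathbf 1_{k=l}$, we have
\begin{equation}\label{positive}
\E\, g_\nn\overline{g_{\nn'}}\ge0,\qquad
\E\, g_\nn\overline{g_{\nn'}}=0\quad\text{if }\xi(\nn)\ne\xi(\nn').
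\end{equation}
For a random trigonometric polynomial $f$ on $\mathbb T^d$, define
\[
\lambda_f(\xi)=\E|\widehat f(\xi)|^2,\qquad
[f]=\norm{\lambda_f}_{\ell^{q/2}}^{1/2},\qquad
\norm f_{\mathcal M}=\sup_{\ell(Q)\ge1}\ell(Q)^{-\sigma}\norm{P_Qf}_{L^\infty}.
\]
Here $P_Q$ is the Fourier projection onto the axis-parallel cube $Q$.

\begin{lem}\label{lem:Morrey}
Let $f(y)=\sum_\nn f_\nn g_\nn e^{i\xi(\nn)\cdot y}$, where the $f_\nn$ are constants and the sum is over $|n_i|\le N$. For every $k<\infty$ and $\epsilon>0$,
\[
(\E\norm f_{\mathcal M}^k)^{1/k}\le C_{r,k,\epsilon}N^\epsilon[f].
\]
\end{lem}

\begin{proof}
By \eqref{positive} and \eqref{Holder}, for every $y$,
\[
\E|P_Qf(y)|^2=\sum_{\xi\in Q}\lambda_f(\xi)\lesssim\ell(Q)^{2\sigma}[f]^2 .
\]
Bernstein's inequality and Lemma \ref{lem:hyper} give $\E\norm{P_Qf}_{L^\infty}^k\lesssim N^d(\ell(Q)^\sigma[f])^k$. There are $O(N^{2d})$ distinct functions $P_Qf$. Sum over them and take $k$ large.
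\end{proof}

\section{Function spaces and their properties}\label{S:spaces}

\subsection{The spaces $X$, $Y$ and $Z$}
Let $V^2_\Delta$ consist of the functions $u$ for which $v(t)=S(-t)u(t)$ is right continuous in $L^2$ and
\[
\norm u_{V^2_\Delta}=\sup_t\norm{v(t)}_{L^2}+\sup_{t_0<\dots<t_K}\Big(\sum_k\norm{v(t_k)-v(t_{k-1})}_{L^2}^2\Big)^{1/2}<\infty .
\]
Let $U^r_\Delta$ be the atomic space with atoms $\sum_k\mathbf 1_{[t_{k-1},t_k)}S(t)v_k$, where $\sum\norm{v_k}_{L^2}^r=1$. We allow unbounded intervals, so that free waves are included. Put $r_0=\frac{2(d+2)}d$. We need the following facts from \cite[\S2]{HHK}. Multilinear $L^r_{t,x}$ estimates for free waves extend to $U^r_\Delta$. We have $U^2_\Delta\subset V^2_\Delta\subset U^{r_0}_\Delta$. For every $K\ge1$, each $u\in V^2_\Delta$ splits as
\begin{equation}\label{split}
u=u'+u'',\qquad K^{-1}\norm{u'}_{U^2_\Delta}+e^K\norm{u''}_{U^{r_0}_\Delta}\lesssim\norm u_{V^2_\Delta}.
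\end{equation}
If the spectrum of $u$ lies in a ball of radius $M$, the Strichartz and Bernstein inequalities give
\begin{equation}\label{Str}
\norm u_{L^r_{t,x}}\lesssim M^{\frac d2-\frac{d+2}r}\norm u_{U^{r_0}_\Delta},\qquad r_0\le r\le\infty .
\end{equation}
Both $2a+2$ and $a(d+2)$ exceed $r_0$.

\begin{dfn}
Let $\Pi_n$ be the Fourier projection onto $n+[-\frac12,\frac12)^d$. Let $X$ consist of the functions in $V^2_\Delta$ with bounded spectrum. We put
\[
\norm u_X^2=\sum_{n\in\Z^d}\norm{\Pi_nu}_{V^2_\Delta}^2,\qquad
\norm u_Y=\sup_{\norm w_X\le1}\norm u_{L^{2a}(|w|^2dxdt)},\qquad
\norm u_Z=\norm u_{L^\infty_tM^q}.
\]
In case (A) we also put $\norm F_{Y'}=\sup_{\norm w_X\le1}\norm F_{L^{2a/m}(|w|^2dxdt)}$.
\end{dfn}

These norms are invariant under space-time translations, so convolution with a finite measure is bounded in each of them. Clearly $\norm u_{V^2_\Delta}+\norm u_Z\lesssim\norm u_X$. Taking for $w$ a Gaussian free wave shows that $Y\subset L^{2a}_{\rm loc}$. H\"older's inequality and \eqref{Str} give
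\begin{equation}\label{Yprop}
\begin{gathered}
\norm{u_1\cdots u_aw}_{L^2_{t,x}}\le\norm w_X\prod\norm{u_i}_Y,\qquad
\norm{u_1\cdots u_m}_{Y'}\le\prod\norm{u_i}_Y,\\
\norm u_Y\lesssim\norm u_{L^{a(d+2)}_{t,x}}\lesssim\Lambda^{d/2}\norm u_X .
\end{gathered}
\end{equation}
The last inequality assumes that the spectrum lies in a ball of radius $\Lambda\ge1$.

\begin{lem}\label{lem:prod}
If $f_i=\Pi_{\xi_i}f_i$ for $0\le i\le a$, then
\[
\norm{f_0\cdots f_a}_{L^2_{t,x}}\lesssim\lr{\diam\{\xi_0,\dots,\xi_a\}}^{-\nu}\prod\norm{f_i}_X .
\]
\end{lem}

\begin{proof}
Normalize the $f_i$, and suppose that the diameter is $D=|\xi_0-\xi_1|$. If $D\lesssim1$, use \eqref{Str} with $r=2a+2$. Otherwise split $f_0$ and $f_1$ by \eqref{split}, and project the pieces onto the original cubes. After a Galilean transformation, the bilinear Strichartz estimate (\cite{Bou98}; see \cite[\S3]{HO} for all $d$) reads
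\[
\norm{S(t)\Pi_{\xi_0}v_0\cdot S(t)\Pi_{\xi_1}v_1}_{L^2_{t,x}}\lesssim D^{-1/2}\norm{v_0}_{L^2}\norm{v_1}_{L^2}.
\]
Placing the other factors in $L^\infty$, we bound the term containing $f_0'f_1'$ by $CK^2D^{-1/2}$. The remaining terms are $O(Ke^{-K})$ by \eqref{Str}. Take $K=\log D$.
\end{proof}

\begin{lem}\label{lem:packets}
Let $L\ge1$. Consider finitely many $h_i$ with $\norm{h_i}_X\le1$ and spectrum in $B(\xi_i,L)$, where $\xi_i\in\Z^d$. Let $\mu_i\ge0$ and $\lambda(\xi)=\sum_{\xi_i=\xi}\mu_i$. Then
\[
\Big\|\Big(\sum_i\mu_i|h_i|^2\Big)^{1/2}\Big\|_Y\lesssim L^d\norm\lambda_{\ell^{q/2}}^{1/2}.
\]
\end{lem}

\begin{proof}
Since $|h_i|^2\lesssim L^d\sum_n|\Pi_nh_i|^2$, it suffices to treat $h_i=\Pi_{\xi_i}h_i$ and to prove the bound without the factor $L^d$. The functions $h_{i_1}\cdots h_{i_a}\Pi_nw$ are almost orthogonal in $n$. Lemma \ref{lem:prod} therefore gives
\[
\iint\Big(\sum_i\mu_i|h_i|^2\Big)^a|w|^2
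\lesssim\sum_n\norm{\Pi_nw}_X^2\sum_{K\ge1\text{ dyadic}}K^{-2\nu}\Big(\sum_{|\xi-n|\le K}\lambda(\xi)\Big)^a .
\]
Now use \eqref{Holder} and $a\sigma<\nu$.
\end{proof}

\subsection{Deterministic multilinear estimates}
Let $\cN(u_1,\dots,u_p)$ denote $\partial(\overline{u_1}\cdots\overline{u_m})$ in case (A), and $u_1\overline{u_2}u_3\cdots u_p$ in case (B). For $I=[-T,T)$ or $I=\R$, define
\[
\Gamma(u_1,\dots,u_p)(t)=\mp i\int_0^t\mathbf 1_I(t')S(t-t')\cN(u_1,\dots,u_p)(t')\,dt',\qquad t\in\R .
\]
All constants below are independent of $I$. Testing against step functions on each unit cube gives
\begin{equation}\label{dual}
\norm{\Gamma(u_1,\dots,u_p)}_X\lesssim\sup_{u_0}|\cB(u_0,\dots,u_p)|,\qquad
\cB=\iint\cN(u_1,\dots,u_p)\overline{u_0}.
\end{equation}
The supremum is over $u_0$ with $\norm{u_0}_X\le1$ that vanish outside a bounded subset of $I$.

In case (A) we decompose $\cB$ by modulation. Let $P_{\le M}$ be a smooth projection with symbol equal to $1$ on $|\xi|\le M$ and supported in $|\xi|\le2M$. Choose a Schwartz function $\chi$ on $\R$ with integral $1$ and Fourier support in $[-1,1]$. With $\mu=M^2/(10(m+1))$, put
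\[
Q_Mu(t)=u(t)-\int\mu\chi(\mu t')S(t')u(t-t')\,dt'.
\]
We write $\mathcal K$ for any space-time convolution with a measure of total variation $O(1)$. The kernel of $S(t)P_{\le M}$ has $L^1$ norm $O(\lr{M^2t}^d)$, so $(1-Q_M)P_{\le 2M}$ is of type $\mathcal K$. So is $M^{-1}\partial P_{\le2M}$. Moreover,
\begin{equation}\label{Q}
\norm{MQ_Mu}_{L^2_{t,x}}\lesssim\norm u_{V^2_\Delta},\qquad
MQ_MP_{\le M}u=\mathcal KF\quad\text{if }(i\partial_t+\Delta)u=\partial F .
\end{equation}
The first bound follows from $\norm{v(\cdot+t')-v}_{L^2_{t,x}}^2\le|t'|\norm u_{V^2_\Delta}^2$, where $v=S(-t)u$. For the second, an integration by parts gives
\[
Q_Mu(t)=-i\int\chi_1(\mu t')S(t')\partial F(t-t')\,dt',
\]
where $\chi_1(t)=\mathbf 1_{t>0}-\int_{-\infty}^t\chi$ decays rapidly.

Write $\cB=\sum_{M\in2^\Z}\cB_M$, where
\[
\cB_M=\cB(P_{\le M}u_0,\dots,P_{\le M}u_m)-\cB(P_{\le M/2}u_0,\dots,P_{\le M/2}u_m).
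\]
Telescope this difference. In each resulting term, one factor has frequency at least $M/2$. Such a term vanishes when $1-Q_M$ is applied to every factor, since the time frequencies then add up to at most $-M^2/4+M^2/10<0$. Move $\partial$ onto $u_0$. We find that $|\cB_M|$ is bounded by $O(1)$ terms of the form
\begin{equation}\label{BM}
\iint|\mathcal KMQ_MP_{\le M}u_i|\prod_{j\ne i}|\mathcal KP_{\le M}u_j|,\qquad 0\le i\le m .
\end{equation}
In particular, \eqref{Q} and \eqref{Str} with $r=2m$ give
\begin{equation}\label{low}
|\cB_M|\lesssim M^{\frac{ad-2}2}\prod\norm{u_i}_X\le M^{1/2}\prod\norm{u_i}_X\qquad(M\le1).
\end{equation}

Given $\xi_1,\dots,\xi_p\in\Z^d$, define the output frequency $\xi_0$ and the separation $D$ by
\begin{align*}
\text{(A)}\quad&\xi_0=-\xi_1-\dots-\xi_m,& D&=\min_{0\le i\le m}\diam\{\xi_j:0\le j\le m,\ j\ne i\},\\
\text{(B)}\quad&\xi_0=\xi_1-\xi_2+\dots+\xi_p,& D&=\diam\{\xi_0,\dots,\xi_p\}.
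\end{align*}

\begin{lem}\label{lem:vertex}
If $u_i$ has spectrum in $B(\xi_i,L)$ for $1\le i\le p$, where $L\ge1$, then
\[
\norm{\Gamma(u_1,\dots,u_p)}_X\lesssim L^{pd+1}\lr D^{-\kappa}\prod\norm{u_i}_X .
\]
\end{lem}

\begin{proof}
Splitting into unit cubes produces $O(L^{pd})$ terms and changes $D$ by $O(L)$. We may therefore assume that each $u_i$ in \eqref{dual} has spectrum in one unit cube, at distance $O(1)$ from $\xi_i$.

In case (A), only $O(1)$ values $M>1$ contribute. For these, apply \eqref{Q} and Lemma \ref{lem:prod} to \eqref{BM}. The values $M\le1$ contribute only if $D\lesssim1$, and they are summed by \eqref{low}.

In case (B), it suffices to find two disjoint pairs among $\xi_0,\dots,\xi_p$, each at distance $\gtrsim D$. Indeed, we can then divide the $2a+2$ factors into two equal groups, each containing one pair, and apply Lemma \ref{lem:prod} to both. Take $i,j$ with $|\xi_i-\xi_j|=D$, and let $c>0$ be small. If two of the remaining points are $cD$ apart, we are done. Otherwise the remaining points lie within $cD$ of some point $x$. The alternating sum of all the points vanishes. Hence, if one of $\xi_i,\xi_j$ were within $2cD$ of $x$, the other would be within $2pcD$ of $x$, which is impossible. So we may pair $\xi_i$ and $\xi_j$ with two of the remaining points.
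\end{proof}

\begin{cor}\label{cor:crude}
Fix $i_0$, and suppose that $u_i$ has spectrum in $B(0,\Lambda_i)$, $\Lambda_i\ge1$, for $i\ne i_0$. With $\theta_I=\min(1,|I|)^{1/5}$,
\[
\norm{\Gamma(u_1,\dots,u_p)}_X\lesssim\theta_I\prod_{i\ne i_0}\Lambda_i^{d+1}\prod_i\norm{u_i}_X .
\]
\end{cor}

\begin{proof}
Put $\Lambda=\max\Lambda_i$, and fix a unit cube for each $i\ne i_0$. The outputs of the different $\Pi_nu_{i_0}$ have boundedly overlapping spectra. It is thus enough to bound the constant for a single $n$ by $C\Lambda\theta_I$. By Lemma \ref{lem:vertex} this constant is $O(1)$, and it is $O(|n|^{-1/4})$ if $|n|\gg\Lambda$, because then $D\gtrsim|n|$. Estimating $\cN$ in $L^1_tL^2_x$ shows that it is also $O(|I|(\Lambda+|n|))$. These three bounds imply the claim.
\end{proof}

\begin{lem}\label{lem:linear}
Let $u_1,\dots,u_{p-1}$ have spectrum in $B(0,\Lambda)$, $\Lambda\ge1$. Let $G$ be the operator on $X$ obtained by inserting them in any $p-1$ slots of $\Gamma$. In case {\rm(B)}, $\norm G\lesssim\prod\norm{u_i}_Y$. In case {\rm(A)}, if $(i\partial_t+\Delta)u_i=\partial F_i$, then for every $H\ge2$,
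\[
\norm G\lesssim\log H\Big(\prod_i\norm{u_i}_Y+\sum_i\norm{F_i}_{Y'}\prod_{j\ne i}\norm{u_j}_Y\Big)
+H^{-1/4}\Lambda^{pd+1}\prod_i\norm{u_i}_X .
\]
\end{lem}

\begin{proof}
Case (B) follows from \eqref{dual} and \eqref{Yprop}. In case (A), let $\norm{u_0}_X,\norm{u_m}_X\le1$. We claim that each term \eqref{BM} is bounded by a constant times the expression in parentheses. For $i\in\{0,m\}$, use the first part of \eqref{Q} and \eqref{Yprop}. For $1\le i<m$, use the second part of \eqref{Q} and H\"older's inequality for the measure $(|\mathcal Ku_0|^2+|\mathcal Ku_m|^2)\,dxdt$. The exponents match because $m+(m-2)=2a$. We use this bound for $H^{-1}\le M\le H$.

For $M<H^{-1}$ we use \eqref{low}. For $M>H$, split into unit cubes as in the last two proofs. If $M\gg\Lambda$, only cubes with $D\gtrsim M$ contribute. Hence $|\cB_M|\lesssim M^{-1/4}\Lambda^{pd+1}\prod\norm{u_i}_X$ for all $M\ge1$, and we sum over $M>H$.
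\end{proof}

\section{Probabilistic nonlinear estimates}\label{S:nonlinear}

Fix integers $1\le l<J$ and a number $L\ge1$, and put $N=2^J$. The following expressions arise when the Gaussians with $|n|<2^l$ are frozen.

\begin{dfn}\label{def:tree}
\emph{Trees} are defined recursively.
\begin{enumerate}
\item Each $z_j$ with $l<j\le J$ is a tree, called a \emph{random leaf}.
\item Each nonrandom $b\in X$ with $\norm b_X\le1$ and spectrum in $B(0,L)$ is a tree, called a \emph{fixed leaf}.
\item If $\sT_1,\dots,\sT_p$ are trees, then so is $\Gamma(\sT_1,\dots,\sT_p)$.
\item If $\sT$ is a tree and the $b_i$ are fixed leaves, then $\Gamma(b_1,\dots,R\sT,\dots,b_{p-1})$ is a tree. Here $R$ is a nonrandom operator on $X$ of norm at most $1$. Either $R$ is linear and maps spectrum $E$ into $E+B(0,L)$, or it is antilinear and maps spectrum $E$ into $-E+B(0,L)$.
\end{enumerate}
Each occurrence of $\Gamma$ is called a \emph{vertex}.
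\end{dfn}

The main result of this section is the following.

\begin{prop}\label{prop:tree}
Let $\sT$ have $v$ vertices and random leaves $z_{j_1},\dots,z_{j_r}$, with repetitions allowed. For every $\epsilon>0$,
\[
\E\big(\norm\sT_Y+\norm\sT_Z+N^{-dr}\norm\sT_X\big)\le C_{v,\epsilon}N^\epsilon L^{(pd+1)v+d}\prod_{i=1}^r\alpha_{j_i}.
\]
\end{prop}

In the rest of this section, implicit constants may depend on $v$ and $\epsilon$.

\subsection{A model on the torus}
In case (B) let $\mathcal H=\{(1,\dots,1)\}\subset\Z^{p+1}$. In case (A) let $\mathcal H$ consist of the vectors $(h_0,\dots,h_m)$ with one entry $-m$ and all other entries $1$. For dyadic $K\ge1$, $h\in\mathcal H$ and $n\in K\Z^d$, put $Q_i=h_in+[-2pK,2pK]^d$. For trigonometric polynomials on $\mathbb T^d$, define
\[
\widetilde\Gamma(f_1,\dots,f_p)=\sum_KK^{-\kappa}\sum_{h\in\mathcal H}\sum_{n\in K\Z^d}P_{Q_0}\prod_{i=1}^p(P_{Q_i}f_i)^{\pm},
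\]
where the conjugations are placed as in $\cN$. The symbol of $\widetilde\Gamma$ is
\[
W=\sum_{K,h,n}K^{-\kappa}\prod_{i=0}^p\mathbf 1_{Q_i}(\xi_i).
\]
It satisfies
\begin{equation}\label{W}
\lr D^{-\kappa}\lesssim W\lesssim1 .
\end{equation}
For the lower bound, take the least $K\ge\max(1,D)$, and take $n$ within $K$ of one of the frequencies that define $D$. In case (A) the omitted frequency is minus the sum of the others, so it lies in $-mn+[-2pK,2pK]^d$.

For fixed $K,h,i$, the cubes $Q_i$ overlap boundedly as $n$ varies. Since $\kappa>(p-1)\sigma$, we obtain for each $i_0$
\begin{equation}\label{modelL2}
\norm{\widetilde\Gamma(f_1,\dots,f_p)}_{L^2}\lesssim\norm{f_{i_0}}_{L^2}\prod_{i\ne i_0}\norm{f_i}_{\mathcal M}.
\end{equation}

The \emph{model} $\tT$ of a tree is obtained by four replacements. A random leaf $z_j$ becomes $\sum_{n\in B_j}c_ng_ne_n$, where $e_n(y)=e^{in\cdot y}$. A fixed leaf becomes the constant $1$. The operator $\Gamma$ becomes $\widetilde\Gamma$. Finally, $R$ becomes the identity if it is linear, and conjugation if it is antilinear. Expanding the random leaves, we have
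\[
\sT=\sum_\nn g_\nn\sT_\nn,\qquad \tT(y)=\sum_\nn g_\nn\tT_\nn e^{i\xi(\nn)\cdot y},
\qquad \nn\in B_{j_1}\times\dots\times B_{j_r},
\]
with the same signs in both sums. By induction, $\sT_\nn$ has spectrum in $B(\xi(\nn),C_vL)$. By Lemma \ref{lem:vertex} and \eqref{W},
\begin{equation}\label{major}
\norm{\sT_\nn}_X\le L_v\tT_\nn,\qquad 0\le\tT_\nn\lesssim\prod_ic_{n_i},\qquad L_v:=C_vL^{(pd+1)v}.
\end{equation}

\begin{lem}\label{lem:model}
For every $\epsilon>0$ we have $[\tT]\lesssim N^\epsilon\prod_i\alpha_{j_i}$.
\end{lem}

\begin{proof}
We use induction on $v$. The claim is immediate for a leaf. Let $\mathfrak a$ be one occurrence of a leaf in $\tT$. Replacing it by a variable function defines a random linear or antilinear operator $U_{\mathfrak a}$ on $L^2(\mathbb T^d)$. Apply \eqref{modelL2} along the path from $\mathfrak a$ to the root. This bounds $\norm{U_{\mathfrak a}}$ by the product of the $\mathcal M$ norms of the subtrees attached to the path. H\"older's inequality, Lemma \ref{lem:Morrey} and the induction hypothesis give
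\begin{equation}\label{open}
(\E\norm{U_{\mathfrak a}}^2)^{1/2}\lesssim N^\epsilon\prod\nolimits'\alpha_{j_i},
\end{equation}
where the product is over the random leaves other than $\mathfrak a$.

If there is a fixed leaf $\mathfrak a$, then $\tT=U_{\mathfrak a}1$. Since $[\tT]^2\le\E\norm{\tT}_{L^2}^2$, the claim follows from \eqref{open}.

Suppose that there is no fixed leaf. Then no operator $R$ occurs. Multiplying every $g_n$ by $e^{2\pi i/(p+1)}$ multiplies $\tT$ by the same number, in both cases (A) and (B). Hence $\E\tT=0$. The Poincar\'e inequality and the product rule give
\[
\lambda_{\tT}(\xi)\lesssim\sum_{\mathfrak a}\sum_{n\in B_{j(\mathfrak a)}}k_{\mathfrak a}(\xi,n)\,c_n^2,\qquad
k_{\mathfrak a}(\xi,n)=\E|\widehat{U_{\mathfrak a}e_n}(\xi)|^2,
\]
where $j(\mathfrak a)$ is the index of the leaf $\mathfrak a$. By Parseval's identity, every row sum and every column sum of $k_{\mathfrak a}$ is at most $\E\norm{U_{\mathfrak a}}^2$. By Schur's test, this number also bounds the norm of $k_{\mathfrak a}$ on $\ell^{q/2}$. We conclude with \eqref{open}.
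\end{proof}

\subsection{Return to $\R^d$}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Put $\alpha=\prod\alpha_{j_i}$. By \eqref{major}, $\sum_\nn\tT_\nn\lesssim N^{dr}\alpha$, which gives the bound in $X$.

Write $\sT_\nn=L_v\tT_\nn h_\nn$ with $\norm{h_\nn}_X\le1$, and put
\[
\mu_\nn=\sum_{\nn'}\tT_\nn\tT_{\nn'}\,\E\, g_\nn\overline{g_{\nn'}} .
\]
By \eqref{positive}, $\mu_\nn\ge0$ and $\sum_{\xi(\nn)=\xi}\mu_\nn=\lambda_{\tT}(\xi)$. Using \eqref{positive} again, together with $2|hh'|\le|h|^2+|h'|^2$, we get the pointwise bound
\begin{equation}\label{variance}
\Sigma(t,x)^2:=\E|\sT(t,x)|^2\le L_v^2\sum_\nn\mu_\nn|h_\nn(t,x)|^2 .
\end{equation}
The same bound holds with $\Pi_n\sT$ and $\Pi_nh_\nn$ in place of $\sT$ and $h_\nn$.

\emph{The norm $Y$.} Put $r_1=a(d+2)$. By \eqref{variance}, Lemma \ref{lem:packets} and \eqref{Yprop},
\[
\norm\Sigma_Y\lesssim L_vL^d[\tT],\qquad
\norm\Sigma_{L^{r_1}}\lesssim L_vL^{d/2}\norm{\lambda_{\tT}}_{\ell^1}^{1/2}\lesssim L_vL^dN^d[\tT].
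\]
We have $|\sT|\le N^\epsilon\Sigma+\sT'$, where $\sT'=|\sT|\mathbf 1_{|\sT|>N^\epsilon\Sigma}$. Lemma \ref{lem:hyper}, applied at each point, gives $\E\norm{\sT'}_{L^{r_1}}^{r_1}\le C_kN^{-k}\norm\Sigma_{L^{r_1}}^{r_1}$ for every $k$. Since $L^{r_1}\subset Y$, we obtain $\E\norm\sT_Y\lesssim N^\epsilon L_vL^d[\tT]$. Now apply Lemma \ref{lem:model}.

\emph{The norm $Z$.} For fixed $t$, the projected form of \eqref{variance} gives
\[
\E\norm{\Pi_n\sT(t)}_{L^2}^2\le L_v^2\sum_{|\xi-n|\lesssim L}\lambda_{\tT}(\xi).
\]
Lemma \ref{lem:hyper} and Young's inequality then give $\E\norm{\sT(t)}_{M^q}\lesssim L_vL^d[\tT]$.

There are $O(N^{dr})$ functions $S(-t)h_\nn(t)$. Each is right continuous and has $2$-variation at most $1$. We can therefore divide $\R$ into $O(N^{3dr})$ intervals, on each of which all these functions oscillate by at most $N^{-dr}$ in $L^2$. Choose one time $t_i$ in each interval. Since $S(t)$ is an isometry of $M^q$,
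\[
\norm\sT_Z\lesssim\max_i\norm{\sT(t_i)}_{M^q}+N^{-dr}L_v\sum_\nn|g_\nn|\tT_\nn .
\]
By Lemma \ref{lem:hyper} with a high moment, the maximum costs only a factor $N^\epsilon$ in expectation. The last term has expectation $O(L_v\alpha)$. Lemma \ref{lem:model} completes the proof.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\subsection{The power series}
Introduce real formal variables $\zeta_1,\zeta_2,\dots$. Let $u=\sum_{\kk\ne0}u_\kk\zeta^\kk$ be the unique formal solution of
\begin{equation}\label{formal}
u=z+\Gamma(u),\qquad z=\sum_j\zeta_jz_j,\qquad\Gamma(u):=\Gamma(u,\dots,u).
\end{equation}
For a multi-index $\kk=(k_j)$, put $|\kk|=\sum k_j$ and $\wt\kk=\sum jk_j$. Let
\[
\cA=D\Gamma(u)=\sum_{i=1}^p\Gamma(u,\dots,\,\cdot\,,\dots,u)=\sum_{\kk\neq0}\cA_\kk\zeta^\kk .
\]
The $\cA_\kk$ are real-linear operators on $X$, and $\Gamma(u)=\frac1p\cA u$. We write $\Gamma_{\ge2}(u,y)=\Gamma(u+y)-\Gamma(u)-D\Gamma(u)y$. A superscript $J$ means that $\zeta_j$ is set to zero for $j>J$. The coefficient $u^J_\kk$ has spectrum in $B(0,C2^J|\kk|)$.

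For radii $\rho=(\rho_j)$ and a normed space $E$, put $\norm u_{\rho,E}=\sum\rho^\kk\norm{u_\kk}_E$. Similarly, $\norm\cA_\rho=\sum\rho^\kk\norm{\cA_\kk}$.

Let $0<\eta<1$ and $A\ge1$ be constants, to be chosen below. For $J$ a power of $2$, define
\[
\rho(J)_j=2^{\delta j(1+(j/J)^\eta)},\qquad
\cD_J=\Big\{\kk:\ k_j=0\text{ for }j>J,\ \ \sum_jk_j\,j\,(j/J)^\eta\le AJ\Big\}.
\]
When $J$ is understood, we write $\rho=\rho(J)$ and $\bar\rho=\rho(J/2)$. For $j\le J$ we have $2^{\delta j}\le\rho_j\le\bar\rho_j\le2^{3\delta j}$. If $\kk$ is supported in $j\le J$, then
\begin{equation}\label{shrink}
\rho^\kk\le2^{-\delta(2^\eta-1)AJ}\bar\rho^{\,\kk}\qquad\text{for }\kk\notin\cD_J .
\end{equation}
The set $\cD_J$ is closed under decreasing $\kk$. On it, $|\kk|\le\wt\kk\le AJ^{1+\eta}$. The number of partitions of integers up to $n$ is at most $e^{C\sqrt n}$. Since $\eta<1$, it follows that
\begin{equation}\label{count}
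\#\cD_J=2^{o(J)} .
\end{equation}

\subsection{The estimate for one coefficient}
For $1\le l\le J/2$, put
\[
r_l(\kk)=\sum_{j>l}k_j,\qquad S_l(\kk)=\sum_{j>l}jk_j .
\]
Let $\E_l$ be the conditional expectation given the $g_n$ with $|n|<2^l$. The event
\[
E_{J,l}=\big\{\norm{\cA^l}_{\bar\rho}\le\tfrac12,\ \ \norm{z^l}_{\bar\rho,X}\le2^{(d+4)l}\big\}
\]
depends only on these Gaussians. Finally, put $\Xi_\kk=\norm{u_\kk}_Y+\norm{u_\kk}_Z+\norm{\cA_\kk}$.

\begin{lem}\label{lem:one}
There is $C_0\ge2$, depending only on $d$ and $p$, with the following property. Fix $A$, $\eta$ and $r_*$. If $\kk\in\cD_J$ and $1\le r_l(\kk)\le r_*$, then on $E_{J,l}$
\[
\bar\rho^{\,\kk}\,\E_l\Xi_\kk\le2^{o(J)+C_0lr_l(\kk)-3\delta S_l(\kk)},
\]
where $o(J)$ is uniform in $\kk$ and $l$.
\end{lem}

\begin{proof}
Put $r=r_l(\kk)$. On $E_{J,l}$, the series $\cR=\sum_{n\ge0}(\cA^l)^n$ satisfies $\norm\cR_{\bar\rho}\le2$. Also $\norm{u^l}_{\bar\rho,X}\le2\cdot2^{(d+4)l}$, since $u^l=z^l+\frac1p\cA^lu^l$. By \eqref{formal}, the series $y=u-u^l$ satisfies
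\begin{equation}\label{recursion}
y=G+\cA^l\cR G,\qquad G=z-z^l+\Gamma_{\ge2}(u^l,y).
\end{equation}
Iterate \eqref{recursion} and take the coefficient of $\zeta^\kk$. Split each coefficient of $\cR$ into its linear and antilinear parts. This writes $u_\kk$ as a sum of multiples of trees with $L=C2^l|\kk|\le2^{l+o(J)}$. Their fixed leaves are normalized coefficients of $u^l$, and their operators $R$ are normalized parts of coefficients of $\cR$. For each $j>l$, the random leaf $z_j$ occurs $k_j$ times.

At most $r-1$ vertices of such a tree come from $\Gamma_{\ge2}$. Each of these, and each random leaf, carries at most one further vertex from $\cA^l\cR$. So there are at most $3r$ vertices and at most $3pr$ fixed leaves. By \eqref{count}, there are $2^{o(J)}$ trees. The normalizing factor of each is at most $C_r2^{3pr(d+4)l}\prod_{j\le l}\bar\rho_j^{-k_j}$. By \eqref{blocks}, $\bar\rho_j\alpha_j\lesssim2^{-3\delta j}$. Proposition \ref{prop:tree} therefore gives
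\begin{equation}\label{coef}
\bar\rho^{\,\kk}\,\E_l\big(\norm{u_\kk}_Y+\norm{u_\kk}_Z+2^{-drJ}\norm{u_\kk}_X\big)\le2^{o(J)+C(r+1)l-3\delta S_l(\kk)}
\end{equation}
with $C=C(d,p)$. By \eqref{Yprop}, this also holds when $r=0$. It thus holds for every nonzero $\kk'\le\kk$, with $r_l(\kk')$ in place of $r$.

The operator $\cA_\kk$ is a sum of $2^{o(J)}$ operators as in Lemma \ref{lem:linear}. Their inputs are $u_{\kk_1},\dots,u_{\kk_{p-1}}$, with $\sum\kk_i=\kk$. In case (A), $F_i$ is $\pm\mathbf 1_I$ times the coefficient of $\zeta^{\kk_i}$ in $\overline u^{\,m}$. By \eqref{Yprop}, $\norm{F_i}_{Y'}$ is bounded by $2^{o(J)}$ products of $Y$ norms of coefficients whose indices add up to $\kk_i$. Take $H=2^{KJ}$, with $K$ large in terms of $d,p,r_*$, so that $H^{-1/4}\Lambda^{pd+1}2^{drJ}\le1$. By H\"older's inequality and Lemma \ref{lem:hyper}, the expectation of each product is at most a constant times the product of the expectations. The bound for $\cA_\kk$ now follows from \eqref{coef}.
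\end{proof}

We now choose the cut $l$. Put $\epsilon_0=\delta/C_0$. Fix a power of two $b\ge2/\epsilon_0$, and then fix $0<\eta<1$ with $b^\eta<1+\epsilon_0/2$. None of these depends on $A$.

\begin{lem}\label{lem:cut}
For every $A$ there are $\vartheta>0$ and $r_*$ such that the following holds for large $J$. If $\kk\in\cD_J$ and $r_{J/2}(\kk)\ge1$, then there is an integer $l=l(\kk)\in[\vartheta J,J/2]$ with
\[
l\,r_l(\kk)\le\epsilon_0S_l(\kk),\qquad r_l(\kk)\le r_* .
\]
\end{lem}

\begin{proof}
Let $l_i=Jb^{-i}$, and let $r^{(i)},S^{(i)}$ be the values of $r_l(\kk),S_l(\kk)$ at $l=l_i$. We have $S^{(1)}>J/2$. The definition of $\cD_J$ gives $S^{(i)}\le AJb^{i\eta}$. For $i\ge2$,
\[
S^{(i)}\ge S^{(i-1)}+(r^{(i)}-r^{(i-1)})l_i\ge(1-b^{-1})S^{(i-1)}+l_ir^{(i)}.
\]
If $l_ir^{(i)}>\epsilon_0S^{(i)}$, this implies $S^{(i)}\ge(1+\epsilon_0/2)S^{(i-1)}$. Since $b^\eta<1+\epsilon_0/2$, that cannot hold for all $2\le i\le i_*$ when $i_*=i_*(A)$ is large. Take $\vartheta=b^{-i_*}$ and $r_*=Ab^{i_*(1+\eta)}$.
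\end{proof}

With this choice of $l$, the bound in Lemma \ref{lem:one} is at most $2^{o(J)-2\delta S_l(\kk)}\le2^{o(J)-\delta J}$. Let $\Omega_J$ be the event on which both of the following hold:
\begin{enumerate}
\item[(a)] $\sum_{j\le l}2^{3j}\norm{z_j}_X\le2^{(d+4)l}$ for all $\vartheta J\le l\le J$;
\item[(b)] for each $\kk$ as in Lemma \ref{lem:cut}, either $E_{J,l(\kk)}$ fails or $\bar\rho^{\,\kk}\Xi_\kk\le2^{-\delta J/2}$.
\end{enumerate}
The sum in (a) has expectation $O(2^{(d+3)l})$. Given the low Gaussians, $\Xi_\kk$ is the norm of a polynomial of degree at most $r_*$. Hence Lemma \ref{lem:hyper} and \eqref{count} give
\begin{equation}\label{prob}
P(\Omega\setminus\Omega_J)\le C\exp(-2^{cJ})
\end{equation}
for some $C,c>0$.

\subsection{Summation of the series}

\begin{prop}\label{prop:series}
Let $0<t_*<1$. Either take $I=[-t_*,t_*)$, or take $I=\R$ and replace $\phi$ by $t_*\phi$. With probability at least $1-C\exp(-t_*^{-\gamma})$,
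\[
\sum_\kk2^{\delta\wt\kk}\norm{\cA_\kk}\le\frac14,\qquad
\sum_\kk2^{\delta\wt\kk}\big(\norm{u_\kk}_Y+\norm{u_\kk}_Z\big)<\infty .
\]
\end{prop}

\begin{proof}
Throughout the proof $J$ is large, and the constants $C_1,C_2,\dots$ depend only on $d$ and $p$. In particular they do not depend on $A$.

\textbf{Step 1: an algebra norm.} Consider series $y$ in $\zeta_1,\dots,\zeta_J$ without constant term, such that $y_\kk$ has spectrum in $B(0,C2^J|\kk|)$. Put
\[
\tn y=\sum_\kk\rho^\kk(1+2^{-J}|\kk|)^{d+1}\norm{y_\kk}_X .
\]
Corollary \ref{cor:crude} and \eqref{Yprop} give
\begin{equation}\label{algebra}
\begin{gathered}
\tn{\Gamma(y_1,\dots,y_p)}\le2^{C_1J}\theta_I\prod\tn{y_i},\qquad
\norm y_{\rho,Y\cap Z}\le2^{C_1J}\tn y,\\
\norm{\Gamma(y_1,\dots,\,\cdot\,,\dots,y_{p-1})}_\rho\le2^{C_1J}\theta_I\prod\tn{y_i}.
\end{gathered}
\end{equation}
For the first bound, choose $i_0$ in each term to be the input of largest degree. The same estimates hold with $\bar\rho$ in place of $\rho$.

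\textbf{Step 2: the first scale.} Put $\beta_J=\norm{\cA^J}_{\rho(J)}$. On $\Omega_J$ we have $\tn{z^J}\le2^{C_2J}$. In the second alternative of the proposition we impose (a) on the original $\phi$, so that $\tn{z^J}\le t_*2^{C_2J}$. Suppose that $t_*\le2^{-C_3J}$ with $C_3$ large. Then \eqref{algebra} and induction on the degree give $\tn{u^J}\le2\tn{z^J}$ and $\beta_J\le\frac18$.

We may assume that $t_*$ is small. Let $J_0$ be the largest power of $2$ with $t_*\le2^{-C_3J_0}$. We work on the intersection of the events $\Omega_J$, $J\ge J_0$. By \eqref{prob}, it has the required probability.

\textbf{Step 3: from $J/2$ to $J$.} Let $J\ge2J_0$ and assume $\beta_{J/2}\le\frac14$. We claim that
\begin{equation}\label{step}
\beta_J\le\beta_{J/2}+2^{-\delta J/4},\qquad
\norm{u^J-u^{J/2}}_{\rho,Y\cap Z}\le2^{-\delta J/4}.
\end{equation}
By the assumption and (a), $E_{J,l}$ holds for all $\vartheta J\le l\le J/2$. Hence (b) and \eqref{count} give
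\begin{equation}\label{new}
\sum_{\kk\in\cD_J,\ r_{J/2}(\kk)\ge1}\bar\rho^{\,\kk}\,\Xi_\kk\le2^{-\delta J/3}.
\end{equation}
Let $\pi$ be the truncation of a series to the indices in $\cD_J$, and put $v=\pi u$. By \eqref{new},
\[
\norm{\pi\cA}_{\bar\rho}\le\beta_{J/2}+2^{-\delta J/3}\le\tfrac13 .
\]
Since $v=z^J+\frac1p\pi((\pi\cA)v)$, we get $\norm v_{\bar\rho,X}\le2\cdot2^{(d+4)J}$.

The polynomials $v$, $\Gamma(v)$ and $D\Gamma(v)$ have degree at most $pAJ^{1+\eta}$. So the weight $(1+2^{-J}|\kk|)^{d+1}$ is $1+o(1)$ on their terms. Put
\[
e=z^J+\Gamma(v)-v=(1-\pi)\Gamma(v).
\]
Apply \eqref{algebra} with the radii $\bar\rho$, and then \eqref{shrink}. This gives
\[
\tn e+\norm{(1-\pi)D\Gamma(v)}_\rho\le2^{-A'J},\qquad A'=\delta(2^\eta-1)A-C_4 .
\]
Since $\pi D\Gamma(v)=\pi\cA$, it follows that
\begin{equation}\label{DG}
\norm{D\Gamma(v)}_\rho\le\beta_{J/2}+2^{-\delta J/3}+2^{-A'J}.
\end{equation}
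If $A'\ge1$, the operator $D\Gamma(v)$ therefore has norm at most $\frac12$ with respect to $\tn\cdot$.

The remainder $y=u^J-v$ solves
\[
y=e+D\Gamma(v)y+\Gamma_{\ge2}(v,y).
\]
Let $x_n$ be the norm $\tn\cdot$ of the part of $y$ of degree at most $n$. On the right side, the terms of degree at most $n+1$ involve only that part. Hence $x_0=0$ and, as long as $x_n\le1$,
\[
x_{n+1}\le2^{-A'J}+\tfrac12x_n+2^{C_5J}x_n^2 .
\]
If $A'\ge C_5+1$, induction gives $\tn y\le4\cdot2^{-A'J}$. By \eqref{algebra},
\begin{equation}\label{rem}
\norm{\cA^J-D\Gamma(v)}_\rho+\norm y_{\rho,Y\cap Z}\le2^{(C_6-A')J}.
\end{equation}
We fix $A$ once and for all so that $A'\ge\max(C_5,C_6)+1$. Every term of $u^J-u^{J/2}$ either belongs to $y$ or is counted in \eqref{new}. Thus \eqref{new}, \eqref{DG} and \eqref{rem} prove \eqref{step}.

Since $J_0$ is large, \eqref{step} keeps $\beta_J\le\frac14$ for all $J\ge J_0$. The proposition follows because $\rho(J)_j\ge2^{\delta j}$.
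\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:LWP} and \ref{thm:GWP}]
Apply Proposition \ref{prop:series} with $t_*=T$ or $t_*=\eps$. Differentiating \eqref{formal} in $\zeta_j$ gives $\partial_{\zeta_j}u=z_j+\cA\,\partial_{\zeta_j}u$. Therefore
\begin{equation}\label{deriv}
\sum_\kk k_j2^{\delta(|\kk|-1)}\norm{u_\kk}_X\le2\norm{z_j}_X .
\end{equation}
Now set every $\zeta_i$ equal to $1$. By \eqref{deriv} and the bound on the spectra,
\begin{equation}\label{smooth}
\norm{u^j-u^{j-1}}_{L^\infty_tH^k}\lesssim_k2^{jk}\norm{z_j}_X\qquad(k\ge0),
\end{equation}
and the series for $u^j$ converges absolutely in these norms. So $u^j$ is a smooth solution on $I$ with the datum truncated at $N=2^j$. By deterministic uniqueness it equals $u_N$.

By Proposition \ref{prop:series}, the series $\sum u_\kk$ converges absolutely in $Y\cap Z$. This gives the convergence of $u_N$, and, on grouping the terms by degree, that of the Picard series. The equation then shows that $\cN(u_N)$ converges in distributions. Finally, each $S(-t)u_\kk(t)$ has limits in $L^2$ as $t\to\pm\infty$, because $u_\kk\in V^2_\Delta$. Scattering follows from the uniform convergence in $M^q\subset M^{q_*}$.
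\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Hs}]
Use \eqref{smooth} with $k=0$ and $k=s+1$. A Littlewood--Paley decomposition and Schur's test give
\[
\norm{u-u^J}_{L^\infty_tH^s}^2\lesssim\sum_{j>J}2^{2js}\norm{z_j}_X^2 .
\]
The full sum has expectation $O(\norm\phi_{H^s}^2)$, so its tail tends to zero almost surely. Each $u^J$ scatters in $H^s$, and hence so does $u$.
\end{proof}

\subsection{Large data}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Each $\phi_n$ is a Schwartz function. The equation is defocusing and energy-subcritical, so $u_N$ is a global Schwartz solution. It suffices to consider positive times.

\textbf{Step 1: weights.} Fix a large integer $K=K(d)$. We claim that almost surely there is $T>0$ such that
\begin{equation}\label{weights}
x^\beta S(-t)u_N(t)\ \text{ converges in }C([-T,T];M^q)\quad\text{for all }|\beta|\le K .
\end{equation}
The function $x^\beta\phi_n$ has spectrum in $n+[-1,1]^d$. By the Leibniz rule on the Fourier side, \eqref{blocks} remains true with $c_n=\max_{|\beta|\le K}\norm{x^\beta\phi_n}_{L^2}$. In \eqref{formal}, replace $\zeta_jz_j$ by
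\[
\sum_{|\beta|\le K}\zeta_{j,\beta}\,S(t)\sum_{n\in B_j}g_n\frac{(ix)^\beta}{\beta!}\phi_n ,
\]
and give $\zeta_{j,\beta}$ the weight and the radii of $\zeta_j$. Section \ref{S:nonlinear} used only the spectra of the $\phi_n$ and the upper bounds $c_n$. A fixed number of labels $\beta$ does not affect \eqref{count}. Thus the proof of Proposition \ref{prop:series} applies to the labelled series.

The components of $\mathcal J=S(t)\,ix\,S(-t)=ix-2t\nabla$ commute with each other. In case (B) they obey the Leibniz rule on $\Gamma$. Consequently $\mathcal J^\beta u_\kk/\beta!$ is the sum of the labelled coefficients lying over $\kk$ whose labels add up to $\beta$. Their absolute summability in $Z$ proves \eqref{weights}.

\textbf{Step 2: the pseudo-conformal transform.} Define $v_N$ by
\[
u_N(t,x)=t^{-d/2}e^{i|x|^2/4t}\,\overline{v_N(1/t,x/t)} .
\]
With $\tau=1/t\in(0,1/T]$, we have
\[
(i\partial_\tau+\Delta)v_N=\tau^{ad-2}|v_N|^{2a}v_N,\qquad S(-\tau)v_N(\tau)=\mathcal F\,S(-t)u_N(t).
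\]
Here $\mathcal Ff(\xi)$ is the complex conjugate of $(4\pi i)^{-d/2}\int e^{-i\xi\cdot x/2}f(x)\,dx$, so $\mathcal F$ is an isometry of $L^2$. Write
\[
v_N=y_N+w_N,\qquad y_N(\tau)=S(\tau)\mathcal F\,S(-T)u_N(T),\qquad w_N(1/T)=0,
\]
and put $r=2a+2>q$.

By \eqref{weights}, the derivatives of $y_N(0)$ of order at most $K$ converge in $\ell^q(L^2)$, where the $L^2$ norms are taken over unit cubes. By the local Sobolev embedding, $y_N(0)$ converges in $W^{K-d,r}$. The operator $S(\tau)\lr\nabla^{-2d-2}$ has an integrable kernel, uniformly for bounded $\tau$. So, if $K$ is large, $y_N$ converges in $L^\infty([0,1/T];W^{2,r})$.

\textbf{Step 3: energy bounds.} Put
\[
\mathcal E=\tfrac12\norm{\nabla w_N}_{L^2}^2+\tfrac1r\tau^{ad-2}\norm{v_N}_{L^r}^r .
\]
The equation gives
\begin{gather*}
\mathcal E'=\frac{ad-2}r\tau^{ad-3}\norm{v_N}_{L^r}^r+\tau^{ad-2}\operatorname{Re}\int|v_N|^{2a}v_N\,\overline{i\Delta y_N}\ \ge-C(1+\mathcal E),\\
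\big|\partial_\tau\norm{w_N}_{L^2}^2\big|\le2\tau^{ad-2}\int|v_N|^{r-1}|y_N|\le C(1+\mathcal E),
\end{gather*}
with $C$ independent of $N$. Integrate backward from $\tau=1/T$. This bounds $w_N$ in $H^1$ on $(0,1/T]$, uniformly in $N$. Since $s_c<1$, it also bounds $v_N$ in $L^r$.

Let $(\tilde q,r)$ be Schr\"odinger admissible. The condition $s_c<1$ gives $\tilde q>2$. Let $w=w_N-w_{N'}$ and $y=y_N-y_{N'}$. On an interval $I'$ with right endpoint $\tau_1$, the Strichartz estimates give
\[
\norm w_{L^\infty L^2\cap L^{\tilde q}L^r}\le C\norm{w(\tau_1)}_{L^2}
+C|I'|^{1-2/\tilde q}\big(\norm w_{L^{\tilde q}L^r}+\norm y_{L^{\tilde q}L^r}\big).
\]
Iterating over finitely many short intervals, we see that $w_N$ is Cauchy in $L^\infty((0,1/T];L^2)$. The nonlinearity is bounded in $L^\infty L^{r'}$, so each $S(-\tau)w_N(\tau)$ has a limit in $L^2$ as $\tau\to0$. Finally,
\[
S(-t)u_N(t)=S(-T)u_N(T)+\mathcal F^{-1}S(-\tau)w_N(\tau).
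\]
Since $L^2\subset M^q$, this gives uniform convergence in $M^q$ for $t\ge T$, and scattering.
\end{proof}

\section{Optimality of the range}\label{S:sharp}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\mathbf e$ be a unit vector. In case (A), let $\ell(\xi)$ be the symbol of $\partial$, and choose $\mathbf e$ with $\ell(\pm\mathbf e)\ne0$. If $s<0$, let $K$ be a large constant. Otherwise let $K=c_0N$ with $c_0$ small. In both cases
\begin{equation}\label{super}
N^{-s}K^{\frac d{q_*}-\frac dq}\gtrsim N^{\gamma}\quad\text{for some }\gamma>0 .
\end{equation}
Define $\phi=\phi^{[N]}$ by $\widehat\phi=\varrho\,\mathbf 1_{B(N\mathbf e,K)}$, where $\varrho N^sK^{d/q}=1/\log N$. Then $\norm\phi_{M^q_s}\sim1/\log N$. Let $t=t_N=c_1/K$, with $0<c_1\le T$ small.

The term $U_N$ is $\Gamma(z)$ in case (B) and $m\,\Gamma(\Gamma(z),z,\dots,z)$ in case (A), where now $z=S(t)\phi^\omega$. In both cases the Fourier transform of $S(-t)U_N(t)$ has the form
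\[
F(\xi)=\int_{\xi=\sum\xi_i-\sum\eta_i}\Theta\ \prod_{i=0}^a\widehat{\phi^\omega}(\xi_i)\prod_{i=1}^a\overline{\widehat{\phi^\omega}(\eta_i)} .
\]
Put $\Phi=|\xi|^2-\sum|\xi_i|^2+\sum|\eta_i|^2$. Up to a nonzero constant, $\Theta=\int_0^te^{it'\Phi}dt'$ in case (B). In case (A), carrying out the inner time integration gives, again up to a nonzero constant,
\[
\Theta=\frac{\ell(\xi)\overline{\ell(\xi')}}{|\xi'|^2+\sum|\xi_i|^2}\Big(\int_0^te^{it'\Phi}dt'+O(N^{-2})\Big),\qquad\xi'=-\sum\xi_i .
\]
By homogeneity, the fraction is a fixed nonzero constant times $1+O(K/N)$.

We compute $F_n=\E(\overline{g_n}F)$ by Wick's formula. The covariance
\[
\E\,\widehat{\phi^\omega}(\xi)\overline{\widehat{\phi^\omega}(\eta)}=\widehat\phi(\xi)\widehat\phi(\eta)\sum_k\psi(\xi-k)\psi(\eta-k)
\]
is nonnegative, and it vanishes unless $|\xi-\eta|\lesssim1$. In each pairing, every $\eta_i$ is therefore within $O(1)$ of its partner among the $\xi_j$. The remaining $\xi_j$, and $\xi$ itself, are within $O(1)$ of $n$. The phase $\Phi$ does not change when all the frequencies are shifted by $-N\mathbf e$. Hence $|\Phi|\lesssim K$ in each pairing.

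If $c_0$ and $c_1$ are small and $N$ is large, it follows that $|\Theta-c_*t|\le\frac12|c_*|t$ in every pairing, with one fixed $c_*\ne0$. All the other factors are nonnegative, so
\[
\Big|\int F_n\,d\xi\Big|\gtrsim t\varrho^{2a+1}K^{ad}\qquad\text{for }n\in B(N\mathbf e,K/2).
\]
Each $F_n$ is supported in a ball of radius $O(1)$. Bessel's inequality now gives
\[
(\E\norm{U_N(t)}_{L^2}^2)^{1/2}\gtrsim K^{d/2}\varrho^{2a+1}K^{ad-1}.
\]
The spectrum of $U_N$ lies in $B(N\mathbf e,CK)$, so $\norm{U_N(t)}_{M^q_s}\gtrsim N^sK^{\frac dq-\frac d2}\norm{U_N(t)}_{L^2}$. Since $ad-1=2ad/q_*$, we conclude from \eqref{super} that
\[
(\E\norm{U_N(t)}_{M^q_s}^2)^{1/2}\gtrsim\frac{(\varrho K^{d/q_*})^{2a}}{\log N}\gtrsim\frac{N^{2a\gamma}}{(\log N)^{2a+1}} .
\]
Lemma \ref{lem:hyper} and the Paley--Zygmund inequality complete the proof.
\end{proof}

\end{document}
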